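\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{set}[thm]{Setting}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tX}{\tilde X}
\newcommand{\tB}{\tilde B}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\rmax}{rmax}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\title{On Demailly's Regularization on Singular Complex Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

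\begin{abstract}
We extend Demailly's regularization theorem from complex manifolds to locally
irreducible complex spaces, in particular to all normal spaces. On relatively
compact subsets of such a space, every quasiplurisubharmonic function is the
decreasing limit of functions with analytic singularities, with arbitrarily
small loss of positivity and uniformly convergent Lelong numbers. No K\"ahler
or algebraicity assumption is made. The proof combines peak currents on the
fibres of a resolution with an iterated determinant construction. As an
application, the non-K\"ahler locus of every big class on a normal compact
space is the pole set of a single K\"ahler current with analytic singularities.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
A quasiplurisubharmonic (quasipsh) function $\psi$ has \emph{analytic
singularities} if locally
\[
 \psi=c\log|F|+O(1)
\]
with $c>0$ and a finite tuple $F$ of holomorphic functions. Demailly proved in
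\cite{Dem92} that, on a compact complex manifold, any quasipsh function $\ph$
with $dd^c\ph\geq\gamma$ is the decreasing limit of such functions, in such a
way that the bound $\gamma$ and the Lelong numbers of $\ph$ are almost
preserved. This reduces many questions on positive currents to questions on
coherent ideals.

To our knowledge, it has remained open whether the theorem holds on normal
complex spaces, where much of K\"ahler geometry now takes place. Demailly's
proof rests on the Ohsawa--Takegoshi extension from a point, which fails at
singular points, see \cite{GL18}. One can regularize on a resolution
$\pi\colon\tX\to X$, but positivity is then lost along the fibres of $\pi$.
Restoring it creates poles along the whole singular locus of $X$, so the
resulting functions no longer lie above $\ph$. For this reason, two notions of
non-K\"ahler locus are in use on singular spaces, see \cite{HP24} and
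\cite[Sec.~4]{Vu26}.

The closest earlier results are the following. By Forn\ae ss and Narasimhan
\cite{FN80}, weakly psh functions extend locally to the ambient space, and so
have local smooth approximations. If $\omega$ is a K\"ahler form, then
$\omega$-psh functions are decreasing limits of smooth ones for Hodge classes
on projective varieties, by Coman, Guedj and Zeriahi \cite{CGZ13}, and of
continuous ones on normal compact K\"ahler spaces, by Cho and Choi \cite{CC24}.
These global results concern the case $\gamma=-\omega$, and all Lelong numbers
are lost in the approximation. A non-Archimedean relative of the problem, the
envelope conjecture \cite[Conj.~5.14]{BJ22} for projective varieties, was
recently settled by L.~Wu \cite{Wu26} in characteristic zero and by Fang, Han
and Xia \cite{FHX26} over algebraically closed trivially valued fields. We will
not use any of these results.

\medskip

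For a quasipsh function $\ph$ on a complex space, we set
$\nu(\ph,x):=\liminf_{y\to x}\ph(y)/\log|y-x|$, computed in any local
embedding. Our first main result solves the problem.

\begin{thm}\label{thm:main}
Let $X$ be a reduced, locally irreducible complex space with a Hermitian form
$\omega$, let $\Omega\Subset X$ be open, and let $\pi$ be a projective
resolution of a neighbourhood of $\overline\Omega$. Let $\gamma$ be a
continuous real $(1,1)$-form, and let $\ph$ be a quasipsh function on $X$ with
$dd^c\ph\geq\gamma$. Then there are quasipsh functions $\ph_m$ on $\Omega$,
with analytic singularities and smooth outside their poles, such that
\begin{enumerate}
\item[(i)] $\ph_m$ decreases to $\ph$ at every point of $\Omega$;
\item[(ii)] $dd^c\ph_m\geq\gamma-\eps_m\omega$ with $\eps_m\searrow0$;
\item[(iii)] $\nu(\ph_m,\cdot)\nearrow\nu(\ph,\cdot)$ uniformly on $\Omega$,
and $\nu(\ph_m\circ\pi,\cdot)\nearrow\nu(\ph\circ\pi,\cdot)$ uniformly on
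$\pi^{-1}(\Omega)$.
\end{enumerate}
\end{thm}

\begin{rem}
(a) The singularities of $\ph_m$ are given by holomorphic functions on $X$
itself, with rational coefficients $c$, and $e^{\ph_m}$ is locally H\"older
continuous. By (i), $\ph_m$ is smooth near each point where $\nu(\ph,x)=0$,
whether or not $X$ is singular there.

(b) Local irreducibility cannot be dropped. On $\{zw=0\}\subset\CC^2$, near the
origin, let $\ph=\max\{\log|z|,-\log(-\log|w|)\}$. Its Lelong numbers on the
two branches are $1$ and $0$. Any majorant with analytic singularities is
therefore bounded near $0$, so (i) and (iii) are incompatible.
\end{rem}

One tool in the proof also appears in Sera's work \cite{Ser22} on pushforwards of
Monge--Amp\`ere products, which was in turn inspired by X.~Wu \cite{Wu22}. Near
a compact fibre, a K\"ahler class contains \emph{peak currents}, with one
isolated pole of a fixed size at any prescribed point. Sera uses them to show
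that a singularity at a single point of the fibre is visible on the base, up to
a loss that does not depend on the current. We use the same peak currents on
the fibres of a resolution, as weights in H\"ormander's estimate, in the proof of
our second main result, which
replaces the missing Ohsawa--Takegoshi estimate.

\begin{thm}\label{thm:integrability}
Let $X$ be a locally irreducible analytic subset, of pure dimension, of a
neighbourhood of the closed ball of radius $5$ in $\CC^N$. Let
$\pi\colon\tX\to X$ be a projective resolution, and let $dV$ be a smooth volume
form on $\tX$. There are an integer $L\geq1$ and $R_0>0$ with the following
property. Let $x\in X$ with $|x|<4$, let $0<R\leq R_0$, and let $v\leq0$ be psh
on $\pi^{-1}(B(x,R))$. If $Lv(p)\geq\log R$ for some $p\in\pi^{-1}(x)$, then
\[
 \int_{\pi^{-1}(B(x,R^L))}e^{-2v}\,dV\leq R^{-L}.
\]
\end{thm}

We now outline how Theorem~\ref{thm:main} follows. On a singular space,
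$L^2$-methods produce sections of the sheaf $\pi_*K_{\tX}$ rather than
functions. We present this sheaf by $r$ generators and pass to functions by
taking $r\times r$ determinants. Their columns are relations between the
generators, or coefficient vectors of forms that are square integrable against
$e^{-2k\ph}$. This is a metric version of a Fitting ideal, and it loosely
resembles the pushforward in \cite{Ser22}. To weigh the two kinds of columns
against each other, we need a majorant $\psi\geq\ph$ which already has analytic
singularities. The result is a new majorant $\psi'$ with, roughly,
\[
 \ph\leq\psi'\leq(1-\delta)\psi+\delta\ph ,
\]
where the last $\ph$ is smeared out over small balls. A nonzero determinant
cannot consist of relations only, and as a consequence the loss of positivity
also shrinks by the factor $1-\delta$. Theorem~\ref{thm:integrability} shows
that $\delta>0$ can be taken independent of $\psi$. So we may start with a
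constant and iterate.

\medskip

Let $\theta$ be a smooth closed real $(1,1)$-form on a compact space $X$. A
\emph{K\"ahler current} in the class $\{\theta\}$ is a current
$\theta+dd^c\ph\geq\eps\omega$ with $\ph$ quasipsh and $\eps>0$. The class is
\emph{big} if it contains one. Its \emph{non-K\"ahler locus} $E_{nK}(\theta)$
is the set of points where all these $\ph$ have a positive Lelong number.

\begin{cor}\label{cr:nK}
Let $\{\theta\}$ be a big class on a compact, reduced, locally irreducible
complex space. Then $\{\theta\}$ contains a K\"ahler current with analytic
singularities whose pole set is $E_{nK}(\theta)$ and which is smooth elsewhere.
In particular, $E_{nK}(\theta)$ is analytic.
\end{cor}

On manifolds, this is due to Boucksom \cite{Bou04}. For the non-K\"ahler loci
of nef and big classes on normal K\"ahler spaces, see \cite{HP24,Vu26}. We also
obtain the approximation results of \cite{CGZ13,CC24} without assuming that
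$\omega$ is closed.

\begin{cor}\label{cr:smooth}
Let $\omega$ be a Hermitian form on a compact, reduced, locally irreducible
complex space. Every $\omega$-psh function is the decreasing limit of smooth
$\omega$-psh functions.
\end{cor}

Section~\ref{sc:prelim} fixes the notation and states the $L^2$-results we
need. Theorem~\ref{thm:integrability} is proved in Section~\ref{sc:fibres}.
Section~\ref{sc:det} contains the local theory of the determinants. We glue
them and prove Theorem~\ref{thm:main} in Section~\ref{sc:proof}, and we deduce
the corollaries in Section~\ref{sc:appl}.

\section{Preliminaries}\label{sc:prelim}
\noindent
Throughout, $X$ is reduced and locally irreducible. Treating its connected
components separately, we assume that it has pure dimension $n\geq1$. After
shrinking $X$, we have a projective resolution $\pi\colon\tX\to X$ by Hironaka's
theorem. The normalization of $X$ is a homeomorphism, so \emph{the fibres of
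$\pi$ are connected} by Zariski's main theorem. We fix a Hermitian metric on
$\tX$. It defines the volume form $dV$, pointwise norms of forms, and metric
balls $\Delta(p,d)$. We often omit $dV$ and identify functions on $X$ with
their pullbacks to $\tX$.

\subsection{Quasipsh functions}
Smooth functions, psh functions, forms and Hermitian forms on $X$ are locally
restrictions of such objects under an embedding into $\CC^N$. Psh functions are
not allowed to be identically $-\infty$ on a nonempty open set. A quasipsh
function is locally the sum of a psh and a smooth function. We put
$dd^c=\frac i\pi\partial\bar\partial$. For quasipsh $\ph$ and continuous
$\gamma$, the inequality $dd^c\ph\geq\gamma$ can be tested on $X$, on
$X_{\rm reg}$ or on $\tX$, because the part of $dd^c(\ph\circ\pi)$ carried by a
nowhere dense analytic set is positive.

We write $\rmax_\tau$ for the regularized maximum, see
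\cite[Chp.~I, Lem.~5.18]{Dem12}. It is smooth, convex and nondecreasing,
commutes with adding a constant to all arguments, and lies between $\max$ and
$\max+\tau$. An argument that is at least $2\tau$ below another one can be
omitted.

\begin{df}
A quasipsh function $\psi$ is \emph{tame} if it has analytic singularities with
rational coefficients, is smooth outside its poles, and $e^\psi$ is locally
H\"older continuous in local embeddings.
\end{df}

\begin{lma}\label{lm:tame}
Tame functions are stable under adding smooth functions, under linear
combinations with positive rational coefficients, under $\rmax_\tau$, and under
$(\psi_i)\mapsto\frac1m\log\sum_ie^{m\psi_i}$ for positive integers $m$. The
last two operations preserve a common bound $dd^c\psi_i\geq\gamma$. If $F$ is a
holomorphic map from an open set of $\CC^N$ to $\ell^2$, then $\log|F|$ is tame
on each component of $X$ on which it is not identically $-\infty$.
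\end{lma}

\begin{proof}
The first two assertions are standard. For the H\"older property, note that
$y\mapsto\exp\rmax_\tau(\log y_1,\log y_2,\dots)$ has partial derivatives
bounded by $e^{3\tau}$. For the last assertion, finitely many components of $F$
generate the ideal of all components on a small ball. The functions
$\langle F,\xi\rangle$ with $|\xi|\leq1$ are uniformly bounded there and belong
to this closed ideal. By the open mapping theorem, they are combinations of the
generators with coefficients that are uniformly bounded on a smaller ball. So
$|F|$ is locally comparable to the norm of a finite tuple.
\end{proof}

\subsection{$L^2$-results}
We use the following three theorems. Integrals of $|g|^2$ for forms $g$ of top
degree do not depend on a metric.

\begin{thm}[Ohsawa--Takegoshi, Manivel; \cite{OT87,Man93}]\label{thm:OT}
Let $W$ be a Stein manifold, and let $v$ be psh on $W$. Let
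$s\colon W\to\CC^N$ be holomorphic with $|s|\leq10$ and
$ds:=ds_1\wedge\dots\wedge ds_N\neq0$ along $V=\{s=0\}$. For every holomorphic
form $g$ of top degree on $V$ with $\int_V|g|^2e^{-2v}<\infty$, there is a
holomorphic form $G$ of top degree on $W$ with $G=g\wedge ds$ along $V$ and
$\int_W|G|^2e^{-2v}\leq C_N\int_V|g|^2e^{-2v}$.
\end{thm}

In particular, if $v$ is psh on a ball of radius at most $5$ and
$v(x)>-\infty$, there is a holomorphic function $f$ with $f(x)=1$ and
$\int|f|^2e^{-2v}\leq Ce^{-2v(x)}$.

\begin{thm}[H\"ormander, Demailly; \cite{Dem82}]\label{thm:Hor}
Let $(W,\omega_W)$ be a weakly pseudoconvex K\"ahler manifold of dimension $n$.
Let $A$ be a line bundle with a singular metric of curvature at least
$\omega_W$. Every $\bar\partial$-closed, square integrable, $A$-valued
$(n,1)$-form $f$ equals $\bar\partial g$ with $\|g\|\leq C\|f\|$, where $C$ is
an absolute constant.
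\end{thm}

\begin{thm}[Skoda; \cite{Sko78,Dem82}]\label{thm:Skoda}
Let $W$ be a Stein manifold of dimension $n$, let $s\colon W\to\CC^N$ be
holomorphic and generically nonzero, and let $g$ be a holomorphic $n$-form with
$I:=\int|g|^2|s|^{-2n-4}<\infty$. Then $g=\sum s_ig_i$ for holomorphic
$n$-forms $g_i$ with $\sum\int|g_i|^2|s|^{-2n-2}\leq(n+1)I$.
\end{thm}

\subsection{Charts}\label{ss:charts}
Let $B(x,t)\subset\CC^N$ denote Euclidean balls, and let $B_s=B(0,s)$. A
\emph{chart} is an open subset of $X$ with a closed embedding into a
neighbourhood of $\overline B_5$. Given a chart, we write $\tB$ for the
preimage of a ball $B$ in $\tX$.

The sheaf $\pi_*K_{\tX}$ is a coherent $\cO_{\CC^N}$-module. By Cartan's
Theorem~A, it has generators $\sigma=(\sigma_1,\dots,\sigma_r)$ near
$\overline B_5$. For a holomorphic map $h$ from an open set of $\CC^N$ to
$\CC^r$, we write $\sigma h=\sum h_i\sigma_i$. This is a holomorphic $n$-form
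on an open set of $\tX$. We call $h$ a \emph{relation} if $\sigma h=0$. We fix
a holomorphic matrix $\kappa$ with $r$ rows whose columns generate the sheaf of
relations near $\overline B_5$. Since $\sigma$ is generically nonzero,
\begin{equation}\label{eq:rank}
 \operatorname{rank}\kappa(x)<r\qquad\text{for all }x\in X\cap B_5 .
\end{equation}

For $s\leq4$ and a psh function $v$ on $\tB_s$ which is bounded above, let
$\cL_s(v)$ be the Hilbert space of holomorphic $n$-forms on $\tB_s$ with
$\|g\|^2=\int|g|^2e^{-2v}<\infty$.

\begin{lma}\label{lm:Cartan}
Let $0<s_1<s\leq4$.
\begin{enumerate}
\item[(i)] There is a bounded linear operator $T_0$ from $\cL_s(0)$ to the
space of bounded holomorphic maps $B_{s_1}\to\CC^r$ with $\sigma\,T_0g=g$ on
$\tB_{s_1}$.
\item[(ii)] Every bounded relation $h$ on $B_s$ equals $\kappa b$ for a
holomorphic $b$ with $\sup_{B_{s_1}}|b|\leq C\sup_{B_s}|h|$.
\end{enumerate}
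\end{lma}

\begin{proof}
By Cartan's Theorem~B, $h\mapsto\sigma h$ maps $\cO(B_s)^r$ onto
$H^0(\tB_s,K_{\tX})$, and $b\mapsto\kappa b$ maps onto the space of relations.
Both are continuous maps of Fr\'echet spaces, so they are open. This gives
(ii). For (i), let $T_0g$ be the solution of $\sigma h=g$ of least $L^2$-norm
on a ball of radius between $s_1$ and $s$.
\end{proof}

The next lemma separates a form from its coefficients. It is a variant of the
restriction to the diagonal in \cite{DEL00}.

\begin{lma}\label{lm:diagonal}
Let $B\subset B_s$ be a ball. Let $v$ be psh on $\tB_s$ and $v'$ psh on $B$,
both bounded above. Let $g$ be a holomorphic $n$-form on $\tB$ with
$I:=\int_{\tB}|g|^2e^{-2v-2v'}<\infty$. Then there is a holomorphic map
$B\to\cL_s(v)$, $w\mapsto G_w$, such that
\[
 G_{\pi(p)}(p)=g(p)\ \text{ for }p\in\tB,\qquad
 \int_B\|G_w\|^2e^{-2v'(w)}\leq CI ,
\]
where $C$ depends only on $N$.
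\end{lma}

\begin{proof}
Remove from $X\cap B_s$ the zero set of a suitable holomorphic function, to
obtain a dense Stein manifold $W_0$ over which $\pi$ is an isomorphism. Apply
Theorem~\ref{thm:OT} to $W_0\times B$, the map $(p,w)\mapsto w-\pi(p)$ and the
weight $v(p)+v'(w)$. Write the extension as $G_w(p)\wedge dw$. By the mean
value inequality in $w$, the norms $\|G_w\|$ are locally bounded. Square
integrable holomorphic $n$-forms extend across analytic sets, so $w\mapsto G_w$
is a holomorphic map to $\cL_s(v)$.
\end{proof}

\section{Integrability along the fibres of a resolution}\label{sc:fibres}
\noindent
In this section we fix a chart and prove Theorem~\ref{thm:integrability}. All
constants depend only on the chart, and $R\leq R_0$ with $R_0$ sufficiently
small. For $x\in X\cap B_4$, we abbreviate $W_s:=\tB(x,sR)$.

We first recall the peak currents of \cite[Lem.~6.1]{Ser22}. From a finite
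atlas we obtain, by translation and a fixed dilation, coordinates $\zeta_p$
centred at each $p\in\tB_{9/2}$ and defined for $|\zeta_p|<1$. Let
$v_p:=\chi(|\zeta_p|)\log|\zeta_p|\leq0$, where $\chi$ is a fixed cutoff
function with support in $[0,1)$ and $\chi=1$ on $[0,\frac12]$. The currents
$dd^cv_p$ are uniformly bounded from below. As $\pi$ is projective, there is a
positive Hermitian line bundle $A$ near $\pi^{-1}(\overline B_5)$. Let
$\tilde\omega$ be its curvature form. After replacing $A$ by a power, and
keeping $\tilde\omega$, we have
\begin{equation}\label{eq:peak}
 \Theta(A)+n\,dd^cv_p\geq\tilde\omega\qquad\text{for all }p\in\tB_{9/2}.
\end{equation}

\begin{lma}\label{lm:peak}
Let $a=2n+3$. Let $v\leq0$ be psh on $W_1$, and let $p\in W_{1/2}$ with
$v(p)>-\infty$. There is a section $g\in H^0(W_1,K_{\tX}\otimes A)$ with
\[
 |g(p)|=e^{v(p)},\qquad \int_{W_1}|g|^2e^{-2v}\leq R^{-a},\qquad
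 |g|+|\nabla g|\leq R^{-a}\ \text{ on }W_{3/4}.
\]
\end{lma}

\begin{proof}
Since $\pi$ is Lipschitz, there is $c_0>0$ such that
$\{|\zeta_{p'}|<c_0R\}\subset W_1$ for all $p'\in W_{3/4}$. By
Theorem~\ref{thm:OT}, there is a section $g_0$ on $\{|\zeta_p|<c_0R\}$ with
$|g_0(p)|=e^{v(p)}$ and $\int|g_0|^2e^{-2v}\leq C$. Put
$g_1=\chi(|\zeta_p|/c_0R)\,g_0$. Then
\[
 \int|\bar\partial g_1|^2e^{-2v-2nv_p}\leq CR^{-2n-2}.
\]
The manifold $W_1$ is weakly pseudoconvex. By \eqref{eq:peak} and
Theorem~\ref{thm:Hor}, we can solve $\bar\partial g_2=\bar\partial g_1$ with
the same type of bound. The solution is holomorphic near $p$, and it vanishes
at $p$ because $e^{-2nv_p}$ is not integrable there. Thus $g=g_1-g_2$ has the
required value, and $\int|g|^2e^{-2v}\leq CR^{-2n-2}$. As $v\leq0$, Cauchy's
inequalities give $|g|+|\nabla g|\leq CR^{-2n-2}$ on $W_{3/4}$.
\end{proof}

The proof below spreads a lower bound from one point over the whole fibre. The
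use of connectedness for this purpose is familiar from inequalities of Izumi
type, cf.\ \cite{Izu85,BFJ14}. Here we need uniformity in the fibre and in the
scale, and we obtain it by counting dimensions.

\begin{proof}[Proof of Theorem~\ref{thm:integrability}]
It suffices to find constants $\lambda_0,L_0\geq1$ such that, for psh $v\leq0$
on $W_1$,
\begin{equation}\label{eq:goal}
 v(p_*)\geq\log R\text{ for some }p_*\in\pi^{-1}(x)
 \quad\Longrightarrow\quad
 \int_{\tB(x,R^{L_0})}e^{-2v/\lambda_0}\leq R^{-L_0}.
\end{equation}
Indeed, we then take $L\geq\max\{\lambda_0,L_0\}$ and apply \eqref{eq:goal} to
$\lambda_0v$. Set $\rho=R^{a+2}$, and define
\[
 \mu(p):=\frac1{\log R}\,\sup_{\Delta(p,\rho)}v\ \in[0,\infty)
 \qquad\text{for }p\in W_{1/4}.
\]

\emph{Step 1: nearby points.}
Let $p\in W_{1/4}$ and $\lambda>\mu(p)$. Then $v/\lambda>\log R$ at some point
of $\Delta(p,\rho)$. Apply Lemma~\ref{lm:peak} to $v/\lambda$ at that point. By
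the gradient bound, the resulting section $g=g_{p,\lambda}$ satisfies
\begin{equation}\label{eq:g-large}
 |g|\geq R-2\rho R^{-a}\geq R^2\ \text{ on }\Delta(p,\rho),\qquad
 \int_{W_1}|g|^2e^{-2v/\lambda}\leq R^{-a}.
\end{equation}
The mean value inequality on $\Delta(p',\rho)$ gives, with $b=n(a+2)+a$,
\begin{equation}\label{eq:g-small}
 |g(p')|\leq R^{\mu(p')/\lambda-b}\qquad\text{for all }p'\in W_{1/4}.
\end{equation}
Put $c=b+2$. Comparing the two estimates and letting $\lambda\searrow\mu(p)$,
we find
\begin{equation}\label{eq:near}
 \mu(p')\leq c\,\mu(p)\qquad
 \text{for }p,p'\in W_{1/4}\text{ with }p'\in\Delta(p,\rho).
\end{equation}

\emph{Step 2: points of one fibre.}
The sheaf $\pi_*(K_{\tX}\otimes A)$ is generated by finitely many sections on
$B_5$, say by $J$. Let $Z\subset W_{1/4}$ be a fibre of $\pi$. The restrictions
to $Z$ of all sections in $H^0(W_1,K_{\tX}\otimes A)$ then span a vector space
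of dimension at most $J$. Let $Q=2c(b+aJ+2J+3)$. We claim that
\begin{equation}\label{eq:fibre}
 \mu\leq c\text{ at some point of }Z
 \quad\Longrightarrow\quad\mu\leq cQ^J\text{ on }Z .
\end{equation}
Suppose that this fails. For $i=0,\dots,J$, the set $Z\cap\{\mu\leq cQ^i\}$ is
then neither empty nor equal to $Z$. As $Z$ is connected, some $p_i\in Z$
outside this set has distance less than $\rho$ from it. By \eqref{eq:near},
\[
 cQ^i<\mu(p_i)\leq c^2Q^i .
\]
Let $g_i$ be the section of Step~1 for $p=p_i$ and $\lambda=2c^2Q^i$. Consider
the matrix $(g_i(p_j))_{0\leq i,j\leq J}$, written in unit frames at the $p_j$.
All its entries have modulus at most $R^{-a}$, and the diagonal entries have
modulus at least $R^2$. By \eqref{eq:g-small}, the entries with $j>i$ have
modulus at most $R^{Q/(2c)-b}$. So in the expansion of the determinant, the
diagonal term has modulus at least $R^{2J+2}$, and every other term has modulus
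at most $R^{Q/(2c)-b-aJ}=R^{2J+3}$. For $R_0<1/(J+1)!$, the determinant is
nonzero. Hence $g_0,\dots,g_J$ are linearly independent on $Z$, which is
impossible.

\emph{Step 3: conclusion.}
Apply the \L ojasiewicz inequality \cite[Thm~6.4]{BM88} to the real analytic
function $|\pi(p)-\pi(p')|^2$ on $\tX\times\tX$. It yields a constant
$L_1\geq1$ with the following property for small $\rho$. If
$p,p'\in\tB_{9/2}$ and $|\pi(p)-\pi(p')|\leq\rho^{L_1}$, then some fibre of
$\pi$ meets both $\Delta(p,\rho)$ and $\Delta(p',\rho)$.

Let $p_*$ be as in \eqref{eq:goal}, so that $\mu(p_*)\leq1$, and let
$p'\in\tB(x,\rho^{L_1})$. Choose a fibre for the pair $(p_*,p')$ as above. It
lies in $W_{1/4}$. Using \eqref{eq:near}, \eqref{eq:fibre} and \eqref{eq:near}
in turn, we get $\mu(p')\leq c^2Q^J$. With $\lambda_0=c^2Q^J+1$, estimate
\eqref{eq:g-large} gives
\[
 \int_{\Delta(p',\rho)}e^{-2v/\lambda_0}\leq R^{-a-4}.
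\]
At most $C\rho^{-2n}$ such balls cover $\tB(x,\rho^{L_1})$. This proves
\eqref{eq:goal}.
\end{proof}

\section{Determinants of direct images}\label{sc:det}
\noindent
We keep a fixed chart. Our first lemma controls relations that are given only
on a small ball.

\begin{lma}\label{lm:relations}
Let $s'<4$. There is a constant $C$ such that, for all $x\in X\cap B_{s'}$, all
$0<t\leq1$ and all bounded relations $f$ on $B(x,t)$,
\[
 f(x)=\kappa(x)b\qquad\text{for a vector $b$ with}\qquad
 |b|\leq Ct^{-n-2}\sup|f| .
\]
\end{lma}

\begin{proof}
Assume $|f|\leq1$, and let $f_0$ be the Taylor polynomial of $f$ of degree
$n+1$ at $x$. By Cauchy's inequalities and the Schwarz lemma,
$C(|z-x|/t)^{n+2}$ bounds $|f-f_0|$ on $B(x,t)$ and bounds $|f_0|$ outside this
ball. As $\sigma f=0$, we get
\[
 |\sigma f_0|\leq Ct^{-n-2}|z-x|^{n+2}|\sigma|\qquad\text{on }\tB_4 .
\]
Apply Theorem~\ref{thm:Skoda} on a dense Stein open subset, as in
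Lemma~\ref{lm:diagonal}. It gives $\sigma f_0=\sum(z_i-x_i)g_i$ with
$g_i\in\cL_4(0)$ of norm at most $Ct^{-n-2}$. Fix $s_1\in(s',4)$. By
Lemma~\ref{lm:Cartan}\,(i), the map $f_0-\sum(z_i-x_i)T_0g_i$ is a relation on
$B_{s_1}$, bounded by $Ct^{-n-2}$. Its value at $x$ is $f(x)$. We conclude by
Lemma~\ref{lm:Cartan}\,(ii).
\end{proof}

\begin{set}\label{st:local}
Let $2<s'<s\leq4$ and $s''=(s+s')/2$. Let $u$ be a quasipsh function on
$X\cap B_s$ with $dd^cu\geq0$. Let $\beta$ be a psh function \emph{on the ball}
$B_s$ such that $e^\beta$ is H\"older continuous and $u\leq\beta$ on
$X\cap B_s$. For a positive integer $k$, let $\cH$ be the Hilbert space of
holomorphic maps $h\colon B_{s''}\to\CC^r$ with
\[
 \|h\|^2:=\int_{B_{s''}}|h|^2e^{-2k\beta}
 +\int_{\tB_{s''}}|\sigma h|^2e^{-2ku}<\infty .
\]
For an orthonormal basis $(h_\nu)$ of $\cH$, we put $H=\sum_\nu h_\nu h_\nu^*$.
This is a smooth, positive semidefinite $r\times r$ matrix function on
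$B_{s''}$, and $\{h(x):\|h\|\leq1\}$ is the image of the closed unit ball under
$H(x)^{1/2}$. Constants $C$ may depend on these data, but not on $k$ or on the
point $x$.
\end{set}

\begin{lma}\label{lm:lift}
There is a linear operator $T\colon\cL_s(ku)\to\cH$ of norm at most $C$ such
that $\sigma\,Tg=g$ on $\tB_{s''}$.
\end{lma}

\begin{proof}
Let $g\in\cL_s(ku)$ have norm $1$. Then $\int|g|^2e^{-2k\beta}\leq1$. Apply
Lemma~\ref{lm:diagonal} with $B=B_s$, $v=0$ and $v'=k\beta$. Set
$h(w)=(T_0G_w)(w)$, where $T_0$ is given by Lemma~\ref{lm:Cartan} for
$s_1=s''$. Then $h$ is holomorphic, $\sigma h=g$, and $|h(w)|\leq C\|G_w\|$.
Hence $\|h\|\leq C$. Let $Tg$ be the solution of $\sigma h=g$ of least norm in
$\cH$. It depends linearly on $g$.
\end{proof}

\begin{lma}\label{lm:localize}
Let $x\in X\cap B_{s'}$ and $0<t\leq\tau\leq s''-s'$. Let
$f\colon B(x,\tau)\to\CC^r$ be holomorphic with
$\int_{\tB(x,\tau)}|\sigma f|^2e^{-2ku}\leq1$. Then $f(x)=h(x)+\kappa(x)b$,
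where $h\in\cH$ and
\[
 \|h\|\leq C\tau^{-N},\qquad
 |b|\leq Ct^{-(2N+n+2)}\sup_{B(x,t)}\big(|f|+e^{k\beta}\big).
\]
\end{lma}

\begin{proof}
Apply Lemma~\ref{lm:diagonal} to $g=\sigma f$, with $B=B(x,\tau)$, $v=ku$ and
$v'=0$. The elements $h_w:=TG_w\in\cH$ depend holomorphically on $w$. By the
mean value inequality, $\|h_w\|\leq C\tau^{-N}$ for $w\in B(x,\tau/2)$. Using
it once more, we get
\[
 |h_w(w)|\leq Ct^{-2N}\sup_{B(x,t)}e^{k\beta}\qquad\text{for }w\in B(x,t/2).
\]
The map $w\mapsto f(w)-h_w(w)$ is a relation on $B(x,t/2)$. Apply
Lemma~\ref{lm:relations} to it, and take $h=h_x$.
\end{proof}

We can now bound the determinant from below. The point is that $P_0$ does not
depend on $\beta$.

\begin{prop}\label{pr:lower}
There is an integer $P_0$, depending only on the chart and on $r$, with the
following property. In Setting~\ref{st:local}, there is an integer $C_0$ such
that, for all large $k$,
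\[
 \tfrac12\log\det H\geq rk\beta-P_0k(\beta-u)-C_0(\log k-\beta)
\]
at every point of $X\cap B_{s'}$ where $u>-\infty$.
\end{prop}

\begin{proof}
Let $x$ be such a point, and put $\ell=\log k-\beta(x)$. Let $\alpha\leq1$ be a
H\"older exponent of $e^\beta$, and let $M\geq2/\alpha$. For large $k$,
uniformly in $x$, we have $\ell\geq1$ and
\[
 |e^\beta-e^{\beta(x)}|\leq C\big(e^{\beta(x)}/k\big)^2
 \leq e^{\beta(x)}/(2k)\qquad\text{on }B(x,e^{-M\ell}).
\]
So $|\beta-\beta(x)|\leq1/k$ on this ball. Take $L$ from
Theorem~\ref{thm:integrability}, and set
\[
 v=k\big(u-\beta(x)\big)-1,\qquad \log R=-M\ell+Lv(x).
\]
Then $R$ is uniformly small for large $k$, we have $v\leq0$ on $\tB(x,R)$, and
$Lv(x)\geq\log R$. Theorem~\ref{thm:integrability} yields
\[
 \int_{\tB(x,R^L)}e^{-2ku}\leq R^{-L}e^{-2k\beta(x)} .
\]
Therefore Lemma~\ref{lm:localize} applies, with $t=\tau=R^L$, to any constant
vector $f$ with $|f|\leq R^Le^{k\beta(x)}$. It gives $f=h(x)+\kappa(x)b$ with
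\[
 \|h\|+e^{-k\beta(x)}|b|\leq CR^{-L(2N+n+2)}.
\]
By Theorem~\ref{thm:OT} on the ball $B_s$, there is a holomorphic function
$f_1$ with $f_1(x)=1$ and $\int|f_1|^2e^{-2k\beta}\leq Ce^{-2k\beta(x)}$. Since
$f_1\kappa b$ is a relation, $h+f_1\kappa b$ is an element of $\cH$ of norm at
most $CR^{-L(2N+n+2)}$. Its value at $x$ is $f$. Thus all eigenvalues of
$H(x)^{1/2}$ are at least
\[
 C^{-1}R^{L(2N+n+3)}e^{k\beta(x)} .
\]
Inserting the value of $R$ proves the claim with $P_0=rL^2(2N+n+3)$.
\end{proof}

\section{Proof of the regularization theorem}\label{sc:proof}
\noindent
We use the notation of Theorem~\ref{thm:main}. After shrinking $X$ around
$\overline\Omega$, subtracting a constant from $\ph$ and rescaling $\omega$, we
may assume that $\ph\leq-2$ and $-\omega\leq\gamma\leq\omega$. For $p\in\tX$,
let
\[
 S_d(p):=\sup_{\Delta(p,d)}\ph\circ\pi .
\]

\subsection{Majorants}
Fix $0<\eps<\frac13$. By the continuity of $\gamma$, there are finitely many
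small charts, rescaled to have the size required in Section~\ref{ss:charts},
and real quadratic polynomials $q_j$ on them with
\[
 |q_j|\leq1,\qquad\gamma-\eps\omega\leq dd^cq_j\leq\gamma ,
\]
such that the sets $U_j(1)$ cover $\overline\Omega$. Here $U_j(s)$ denotes
$X\cap B_s$ in the $j$th chart. By adding coordinates and repeating generators,
we arrange that $N$ and $r$ are the same for all charts. Fix an integer
$P\geq2r$ which is at least the number $P_0$ of Proposition~\ref{pr:lower} for
every chart, and put $\delta=1/P$.

\begin{df}\label{df:majorant}
Let $2\eps\leq\eta\leq1$. An \emph{$\eta$-majorant} is a tame function $\psi$
on $\Omega$ with the following properties.
\begin{enumerate}
\item[(a)] $dd^c\psi\geq\gamma-\eta\omega$.
\item[(b)] $\psi(\pi(p))\leq(1-\eta)S_d(p)+\eta|\log d|$ for all
$p\in\pi^{-1}(\Omega)$ and $0<d\leq1/e$.
\item[(c)] There are $s\in(2,4]$ and psh functions $\beta_j$ on $B_s$, with
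$e^{\beta_j}$ H\"older continuous, such that $\ph-q_j\leq\beta_j$ on $U_j(s)$
and $\beta_j\leq\psi-q_j$ on $\Omega\cap U_j(2)$.
\end{enumerate}
\end{df}

These conditions imply $\ph\leq\psi\leq1$. The function $\psi=0$ is a
$1$-majorant, with $\beta_j=-1$.

\begin{prop}\label{pr:step}
If there is an $\eta$-majorant, then there is an $\eta'$-majorant for
$\eta'=(1-\delta)\eta+2\delta\eps$.
\end{prop}

The proof occupies the next two subsections. Let $\psi$, $s$ and $\beta_j$ be
as in Definition~\ref{df:majorant}, and fix $s'\in(2,s)$. In each chart, we are
in Setting~\ref{st:local} with $u_j=\ph-q_j$. This defines $\cH_j$ and $H_j$.
We write $\sigma^j$ and $\kappa^j$ for the generators and the matrix of
relations. From now on $k$ is large. Constants $C$ may depend on $\psi$ and on
the $\beta_j$, but not on $k$.

\subsection{Comparison of the local determinants}
Put $\ell=\log k-\psi$, so that $\ell\geq1$. Fix an integer $M_0\geq2/\alpha$,
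where $\alpha\leq1$ is a common H\"older exponent of the $e^{\beta_j}$. Let
$x\in\Omega\cap U_j(2)$ with $\psi(x)>-\infty$, and let
$t=e^{-M_0\ell(x)}\leq1/k$. By (c), we have on $B(x,2t)$
\[
 e^{\beta_j}\leq e^{(\psi-q_j)(x)}+C\big(e^{\psi(x)}/k\big)^2
 \leq\big(1+\tfrac1k\big)e^{(\psi-q_j)(x)} .
\]
With the mean value inequality, it follows that for $h\in\cH_j$ with
$\|h\|\leq1$,
\begin{equation}\label{eq:sup}
 |h|+e^{k\beta_j}\leq Ct^{-N}e^{k(\psi-q_j)(x)}\qquad\text{on }B(x,t).
\end{equation}
Let $M=(5N+2n+4)M_0$. On $\Omega\cap U_j(2)\cap\{\psi>-\infty\}$, we define
\[
 \Lambda_j=e^{k(\psi-q_j)+M\ell},\qquad
 D_j=\tfrac12\log\det\big(\Lambda_j^{-2}H_j+\kappa^j(\kappa^j)^*\big).
\]
Up to a factor depending only on $r$, the number $e^{2D_j(x)}$ is the volume of
the ellipsoid
\[
 E_j(x)=\big\{\Lambda_j(x)^{-1}h(x)+\kappa^j(x)b\ :\
 \|h\|^2+|b|^2\leq1\big\}\subset\CC^r .
\]
By \eqref{eq:sup}, these ellipsoids lie in a ball of radius $C$.

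The next lemma is a quantitative form of the fact that Fitting ideals do not
depend on the presentation. It is essential that its bound stays finite near the
poles of $\psi$.

\begin{lma}\label{lm:compare}
We have $D_i\leq D_j+C\log k$ wherever both functions are defined.
\end{lma}

\begin{proof}
To simplify the notation, let $j=1$ and $i=2$. By compactness, there is
$\tau_0>0$ such that the following data exist on the ball $B(x,\tau_0)$ of the
first chart, for all $x\in U_1(2)\cap U_2(2)$ and with uniform $C^1$-bounds: a
holomorphic map $\Phi$ to the second chart which induces the identity on $X$,
and holomorphic matrices $\Gamma,\Gamma'$ with $\sigma^2=\sigma^1\Gamma$ and
$\sigma^1=\sigma^2\Gamma'$.

Let $h\in\cH_2$ with $\|h\|\leq1$. On $B(x,1/k)$, set
\[
 f=e^{k(q_2-q_1)(x)}\,\Gamma\cdot(h\circ\Phi).
\]
The function $k(q_2-q_1)$ has bounded oscillation on $X\cap B(x,1/k)$. Hence
\[
 \int_{\tB(x,1/k)}|\sigma^1f|^2e^{-2ku_1}\leq C .
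\]
Moreover, $\Phi$ maps $B(x,t^2)$ into the ball $B(x,t)$ of the second chart. So
\eqref{eq:sup} gives
\[
 |f|+e^{k\beta_1}\leq Ct^{-N}e^{k(\psi-q_1)(x)}\qquad\text{on }B(x,t^2).
\]
We apply Lemma~\ref{lm:localize} with the radii $t^2\leq1/k$. By the choice of
$M$, it yields $f(x)=h_1(x)+\kappa^1(x)b$ with $\|h_1\|\leq Ck^N$ and
$|b|\leq C\Lambda_1(x)$. At the point $x$, this means
\[
 \Gamma\,\Lambda_2^{-1}h=\Lambda_1^{-1}f\in Ck^NE_1 .
\]

The columns of $\Gamma\cdot(\kappa^2\circ\Phi)$ and of $1-\Gamma\Gamma'$ are
uniformly bounded relations for $\sigma^1$ on $B(x,\tau_0)$. By
Lemma~\ref{lm:relations}, their values at $x$ lie in $CE_1$. Writing
$\mathbb B$ for the unit ball of $\CC^r$, we have shown that, at $x$,
\[
 \Gamma E_2\subset Ck^NE_1,\qquad(1-\Gamma\Gamma')\mathbb B\subset CE_1 .
\]
The linear map
$(\xi,\xi')\mapsto\big((1-\Gamma\Gamma')\xi-\Gamma\xi',\ \Gamma'\xi+\xi'\big)$
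is a product of two shears, so it preserves volume. It sends
$\mathbb B\times E_2$ into $Ck^NE_1\times C\mathbb B$. Therefore
$\vol E_2\leq Ck^{2rN}\vol E_1$.
\end{proof}

\begin{lma}\label{lm:upper}
If $D_j$ is defined at $x=\pi(p)$ and $0<d\leq1/e$, then
\[
 D_j(x)\leq k\big(S_d(p)-\psi(x)\big)+C\big(\ell(x)+|\log d|\big).
\]
\end{lma}

\begin{proof}
We omit the index $j$. The $r$ principal semi-axes of $E(x)$ are the values at
$x$ of holomorphic maps $V_i=\Lambda(x)^{-1}h_i+\kappa b_i$ with
$\|h_i\|^2+|b_i|^2\leq1$. So $F=\det(V_1,\dots,V_r)$ satisfies
$|F(x)|=e^{D(x)}$. By \eqref{eq:sup}, we have $|V_i|\leq C$ on $B(x,t)$. As
$\sigma V_i=\Lambda(x)^{-1}\sigma h_i$, Cramer's rule gives
\[
 |F|\,|\sigma|\leq C\Lambda(x)^{-1}\sum\nolimits_i|\sigma h_i|
 \qquad\text{on }\tB(x,t).
\]
Let $d'=\min\{d,t^2\}$. Then $\Delta(p,d')\subset\tB(x,t)$, and
$ku\leq k(S_d(p)-q(x))+C$ on $\Delta(p,d')$. Since $\|h_i\|\leq1$, we obtain
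\[
 \int_{\Delta(p,d')}|F|^2|\sigma|^2\leq Ce^{2k(S_d(p)-\psi(x))}.
\]
Fix $\vartheta\in(0,1)$ so small that $|\sigma|^{-2\vartheta/(2-\vartheta)}$ is
integrable on $\tB_4$. By the mean value inequality and H\"older's inequality,
\[
 |F(x)|^\vartheta\leq C(d')^{-2n}\int_{\Delta(p,d')}|F|^\vartheta
 \leq C(d')^{-2n}\Big(\int_{\Delta(p,d')}|F|^2|\sigma|^2\Big)^{\vartheta/2}.
\]
The claim follows because $|\log d'|\leq|\log d|+2M_0\ell(x)$.
\end{proof}

\subsection{The improved majorant}
\begin{proof}[Proof of Proposition~\ref{pr:step}]
Let $C_0$ be a positive integer for which Proposition~\ref{pr:lower} holds in
all charts, and let $C_1=rM+2C_0$. On $\Omega\cap U_j(2)$, we define
\[
 w_j=\psi+\frac1{Pk}\big(D_j+C_1\ell\big),
\]
with $w_j=-\infty$ where $\psi=-\infty$.

\emph{Lower bound.}
On the ball $B_{s'}$, let
\[
 \beta_j'=\frac1{2Pk}\log\det H_j
 +\Big(1-\frac rP-\frac{C_0}{Pk}\Big)\beta_j+\frac{C_0\log k}{Pk}.
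\]
Proposition~\ref{pr:lower} gives
$\beta_j'\geq\beta_j-\frac{P_0}P(\beta_j-u_j)\geq u_j$ where $u_j>-\infty$, so
$\beta'_j\geq u_j$ on $U_j(s')$. The coefficient of $\beta_j$ is positive for
large $k$. The function $\det H_j$ is smooth on $B_{s''}$, and it is a sum of
squared moduli of holomorphic functions by the Cauchy--Binet formula. Hence
$\beta_j'$ is psh and $e^{\beta_j'}$ is H\"older continuous on $B_{s'}$.

On $\Omega\cap U_j(2)\cap\{\psi>-\infty\}$, we have $\beta_j\leq\psi-q_j$ and
$\frac12\log\det H_j\leq D_j+r\log\Lambda_j$. Therefore
\[
 \beta_j'+q_j\leq\psi+\frac1{Pk}\big(D_j+rM\ell+C_0(\ell+q_j)\big)\leq w_j .
\]
At the poles of $\psi$, we have $\beta_j=\beta_j'=-\infty$. Altogether,
\begin{equation}\label{eq:sandwich}
 \ph\leq\beta_j'+q_j\leq w_j\qquad\text{on }\Omega\cap U_j(2).
\end{equation}

\emph{Positivity.}
Let $F_{j,i}$ be the $\ell^2$-valued holomorphic map whose components are the
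$r\times r$ determinants with $i$ columns from an orthonormal basis of $\cH_j$
and $r-i$ columns from $\kappa^j$. By the Cauchy--Binet formula,
\[
 e^{2D_j}=\sum\nolimits_{i=0}^r\Lambda_j^{-2i}|F_{j,i}|^2 .
\]
The term $i=0$ vanishes on $X$ by \eqref{eq:rank}. Thus
$w_j=\frac1{2Pk}\log\sum_{i=1}^re^{2Pk\,w_{j,i}}$, where
\[
 w_{j,i}=\frac1{Pk}\log|F_{j,i}|+\frac iP\,q_j
 +\Big(1-\frac iP-\frac{C_1-iM}{Pk}\Big)\psi+\mathrm{const}.
\]
The coefficient of $\psi$ is positive and rational. On each component, we
discard the terms that are identically $-\infty$; by \eqref{eq:sandwich}, at
least one remains. Since $i\geq1$ and $\eta\geq\eps$,
\[
 dd^cw_{j,i}\geq\gamma-\Big(\frac iP\,\eps+\Big(1-\frac iP\Big)\eta
 +\frac Ck\Big)\omega
 \geq\gamma-\Big((1-\delta)\eta+\delta\eps+\frac Ck\Big)\omega .
\]
By Lemma~\ref{lm:tame}, $w_j$ is tame and satisfies the last bound.

\emph{Gluing.}
We patch the $w_j$ by Richberg's method \cite{Ric68}. Choose smooth functions
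$0\leq\chi_j\leq1$ with compact support in $U_j(2)$ and $\chi_j=1$ on $U_j(1)$.
For $x\in\Omega$, put
\[
 \psi'(x)=\rmax_{1/k}\big\{w_j(x)+k^{-1/2}\chi_j(x)\ :\ x\in U_j(2)\big\}.
\]
Lemma~\ref{lm:compare} gives $w_i\leq w_j+Ck^{-1}\log k$ on overlaps. Every
$x\in\Omega$ lies in some $U_j(1)$. So for large $k$, all terms with
$\chi_i(x)=0$ can be omitted. Near a point $x_0$, the function $\psi'$ is
therefore the regularized maximum of the terms with $x_0\in\supp\chi_j$. It
follows that $\psi'$ is tame and that
\[
 dd^c\psi'\geq\gamma-\big((1-\delta)\eta+\delta\eps+Ck^{-1/2}\big)\omega .
\]
For large $k$, this is (a) with $\eta'$. As $\psi'\geq w_j$, condition (c)
holds with $s'$ and $\beta_j'$ by \eqref{eq:sandwich}.

\emph{Upper bound.}
Condition (b) is trivial at the poles of $\psi$. Elsewhere, we use
Lemma~\ref{lm:upper} and then (b) for $\psi$:
\begin{align*}
 \psi'&\leq\big(1-\delta-\tfrac Ck\big)\psi+\delta S_d+Ck^{-1/2}|\log d|\\
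 &\leq\big(1-(1-\delta)\eta-\tfrac Ck\big)S_d
 +\big((1-\delta)\eta+Ck^{-1/2}\big)|\log d| .
\end{align*}
Here we used $S_d\leq0$ and $|\log d|\geq1$. For large $k$, this implies (b)
with $\eta'$.
\end{proof}

\subsection{Iteration}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We carry out the construction on a slightly larger open set
$\Omega'\Supset\Omega$. Start with $\psi=0$ and apply
Proposition~\ref{pr:step} repeatedly, with the same charts and hence the same
$\delta$. After $i$ steps, the parameter is $2\eps+(1-\delta)^i(1-2\eps)$,
which is eventually less than $3\eps$. Conditions (a) and (b) do not involve
the charts, and they become weaker as $\eta$ grows. Since $\eps$ was arbitrary,
we obtain for every $\eta\in(0,1)$ a tame function $\psi_\eta$ on $\Omega'$
with
\begin{equation}\label{eq:final}
 dd^c\psi_\eta\geq\gamma-\eta\omega,\qquad
 \ph\leq\psi_\eta\leq(1-\eta)S_d+\eta|\log d|\quad(0<d\leq1/e).
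\end{equation}
Letting first $\eta\to0$ and then $d\to0$, we see that $\psi_\eta\to\ph$ at
every point. Taking $d=1/e$ shows that $\psi_\eta\leq-1$ for $\eta\leq\frac13$.

\emph{Lelong numbers.}
By \eqref{eq:final}, we have
$\sup_{\Delta(p,d)}\psi_\eta\leq(1-\eta)S_{2d}(p)+\eta|\log d|$ for small $d$.
Hence
\[
 (1-\eta)\,\nu(\ph\circ\pi,p)-\eta\leq\nu(\psi_\eta\circ\pi,p)
 \leq\nu(\ph\circ\pi,p).
\]
For $y$ near $x\in\Omega$, take $d=|y-x|$ in \eqref{eq:final}. As $\pi$ is
locally Lipschitz, this gives
$\psi_\eta(y)\leq(1-\eta)\sup_{X\cap B(x,Cd)}\ph+\eta|\log d|$. So the same
inequalities hold for $\nu(\psi_\eta,x)$ and $\nu(\ph,x)$. Moreover,
$\nu(\ph,\pi(p))\leq\nu(\ph\circ\pi,p)$, and the latter is bounded on
$\pi^{-1}(\overline\Omega)$. Thus both kinds of Lelong numbers converge
uniformly as $\eta\to0$.

\emph{Monotonicity.}
Fix $\eta\leq\frac13$ and $\vartheta\in(0,1)$. We claim that
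\begin{equation}\label{eq:monotone}
 \psi_{\eta'}\leq(1-\vartheta)\psi_\eta\quad\text{on $\Omega$, for all
 sufficiently small }\eta'>0 .
\end{equation}
By the H\"older continuity of $e^{\psi_\eta}$ near $\overline\Omega$, there are
$c\in(0,1/e)$ and $M>0$ such that the following holds whenever
$x=\pi(p)\in\Omega$ and $\psi_\eta(x)>-\infty$. For $d=ce^{M\psi_\eta(x)}$,
\[
 S_d(p)\leq\sup_{\Delta(p,d)}\psi_\eta\leq\psi_\eta(x)+\vartheta/2 .
\]
Then \eqref{eq:final} for $\eta'$ and the bound $|\psi_\eta|\geq1$ give
\[
 \psi_{\eta'}(x)\leq\psi_\eta(x)
 +\big(\vartheta/2+\eta'(1+M+|\log c|)\big)\,|\psi_\eta(x)| .
\]
This proves \eqref{eq:monotone} outside the poles of $\psi_\eta$. It extends to
the poles by the continuity of $e^{\psi_\eta}$ and $e^{\psi_{\eta'}}$.

By \eqref{eq:monotone}, we can choose $\frac13\geq\eta_m\searrow0$ inductively
so that the tame functions
\[
 \ph_m:=(1-2^{-m})\,\psi_{\eta_m}
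\]
decrease on $\Omega$. They satisfy (i) and (iii), and (ii) holds with
$\eps_m=\eta_m+2^{-m}$.
\end{proof}

\section{K\"ahler currents and smooth approximation}\label{sc:appl}
\noindent
In this section $X$ is compact, and we apply Theorem~\ref{thm:main} with
$\Omega=X$.

\begin{proof}[Proof of Corollary~\ref{cr:nK}]
Consider the pole sets of all tame functions $\psi$ for which
$\theta+dd^c\psi$ is a K\"ahler current. This family is nonempty by
Theorem~\ref{thm:main}, applied with $\gamma=\eps\omega-\theta$. It is stable
under finite intersections, as one sees by taking $\rmax_1$ of the potentials.
Decreasing sequences of analytic subsets of a compact space are stationary. So
the family has a smallest element $Z$.

A tame function has a positive Lelong number at each of its poles. Hence
$Z$ contains $E_{nK}(\theta)$, because the Lelong number vanishes at every
other point. Conversely, let $x\notin E_{nK}(\theta)$, and choose a K\"ahler
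current $\theta+dd^c\ph$ with $\nu(\ph,x)=0$. For large $m$, the approximation
$\theta+dd^c\ph_m$ is again a K\"ahler current. Since $\ph_m\geq\ph$, we have
$\nu(\ph_m,x)=0$, so $x$ is not a pole of $\ph_m$. Thus $x\notin Z$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cr:smooth}]
Let $\ph$ be $\omega$-psh, and let $\ph_m$ be its approximations for
$\gamma=-\omega$. After subtracting one constant from all of them, we have
$\ph_m\leq0$. The functions
\[
 \rmax_1\big\{\ph_m/(1+\eps_m),\,-m\big\}
\]
are $\omega$-psh and decrease to $\ph$. They are constant near the poles of
$\ph_m$, and therefore smooth on $X$.
\end{proof}

\begin{thebibliography}{FHX26}

\bibitem[BFJ14]{BFJ14}
S.~Boucksom, C.~Favre and M.~Jonsson, \emph{A refinement of Izumi's theorem},
in: Valuation theory in interaction, Eur. Math. Soc., Z\"urich, 2014, 55--81.

\bibitem[BJ22]{BJ22}
S.~Boucksom and M.~Jonsson, \emph{Global pluripotential theory over a trivially
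valued field}, Ann. Fac. Sci. Toulouse Math. \textbf{31} (2022), 647--836.

\bibitem[BM88]{BM88}
E.~Bierstone and P.~D.~Milman, \emph{Semianalytic and subanalytic sets},
Publ. Math. IH\'ES \textbf{67} (1988), 5--42.

\bibitem[Bou04]{Bou04}
S.~Boucksom, \emph{Divisorial Zariski decompositions on compact complex
manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{37} (2004), 45--76.

\bibitem[CC24]{CC24}
Y.-W.~L.~Cho and Y.-J.~Choi, \emph{Continuity of solutions to complex
Monge--Amp\`ere equations on compact K\"ahler spaces}, arXiv preprint, 2024.

\bibitem[CGZ13]{CGZ13}
D.~Coman, V.~Guedj and A.~Zeriahi, \emph{Extension of plurisubharmonic
functions with growth control}, J. Reine Angew. Math. \textbf{676} (2013),
33--49.

\bibitem[DEL00]{DEL00}
J.-P.~Demailly, L.~Ein and R.~Lazarsfeld, \emph{A subadditivity property of
multiplier ideals}, Michigan Math. J. \textbf{48} (2000), 137--156.

\bibitem[Dem82]{Dem82}
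J.-P.~Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un
fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e
k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{15} (1982),
457--511.

\bibitem[Dem92]{Dem92}
J.-P.~Demailly, \emph{Regularization of closed positive currents and
intersection theory}, J. Algebraic Geom. \textbf{1} (1992), 361--409.

\bibitem[Dem12]{Dem12}
J.-P.~Demailly, \emph{Complex analytic and differential geometry}, online book,
2012.

\bibitem[FHX26]{FHX26}
Y.~Fang, J.~Han and M.~Xia, \emph{The envelope property for unibranch
projective varieties}, arXiv:2611.26301.

\bibitem[FN80]{FN80}
J.~E.~Forn\ae ss and R.~Narasimhan, \emph{The Levi problem on complex spaces
with singularities}, Math. Ann. \textbf{248} (1980), 47--72.

\bibitem[GL18]{GL18}
Q.~Guan and Z.~Li, \emph{A characterization of regular points by
Ohsawa--Takegoshi extension theorem}, J. Math. Soc. Japan \textbf{70} (2018),
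403--408.

\bibitem[HP24]{HP24}
C.~Hacon and M.~P\u aun, \emph{On the canonical bundle formula and adjunction
for generalized Kaehler pairs}, arXiv preprint, 2024.

\bibitem[Izu85]{Izu85}
S.~Izumi, \emph{A measure of integrity for local analytic algebras},
Publ. Res. Inst. Math. Sci. \textbf{21} (1985),  719--735.

\bibitem[Man93]{Man93}
L.~Manivel, \emph{Un th\'eor\`eme de prolongement $L^2$ de sections holomorphes
d'un fibr\'e hermitien}, Math. Z. \textbf{212} (1993), 107--122.

\bibitem[OT87]{OT87}
T.~Ohsawa and K.~Takegoshi, \emph{On the extension of $L^2$ holomorphic
functions}, Math. Z. \textbf{195} (1987), 197--204.

\bibitem[Ric68]{Ric68}
R.~Richberg, \emph{Stetige streng pseudokonvexe Funktionen}, Math. Ann.
\textbf{175} (1968), 257--286.

\bibitem[Ser22]{Ser22}
M.~L.~Sera, \emph{On Lelong numbers of generalized Monge--Amp\`ere products},
arXiv:2203.13499.

\bibitem[Sko78]{Sko78}
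H.~Skoda, \emph{Morphismes surjectifs de fibr\'es vectoriels semi-positifs},
Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{11} (1978), 577--611.

\bibitem[Vu26]{Vu26}
D.-V.~Vu, \emph{Big and nef cohomology classes on compact K\"ahler spaces},
arXiv:2609.07489.

\bibitem[Wu22]{Wu22}
X.~Wu, \emph{Pseudo-effective and numerically flat reflexive sheaves},
J. Geom. Anal. \textbf{32} (2022), article 124.

\bibitem[Wu26]{Wu26}
L.~Wu, \emph{On the local theory of non-archimedean psh functions},
arXiv:2609.27610.

\end{thebibliography}
\end{document}
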